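\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\actson}{\curvearrowright}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\Large\bf Ergodicity and Krieger type of Bernoulli actions\\[0.5ex] of nonamenable groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
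We prove that a nonsingular Bernoulli action of any countable group is either dissipative or weakly mixing, provided that the densities of its marginals are pointwise bounded away from $0$ and $\infty$. For nonamenable groups we determine its type, with no growth condition on the associated $1$-cocycle. We then show that boundedness cannot be omitted. The free groups $\F_n$, $2\le n<\infty$, and the surface groups admit Bernoulli actions that are conservative but not ergodic, as well as ergodic Bernoulli actions of type II$_\infty$ and of type III$_\lambda$ for every $\lambda\in[0,1]$.
\end{abstract}

\section{Introduction}

Let $G$ be a countably infinite group and let $(\mu_g)_{g\in G}$ be equivalent probability measures on a standard Borel space $X_0$. Kakutani's theorem \cite{Ka48} tells when the Bernoulli action
$$G\actson (X,\mu)=\prod_{g\in G}(X_0,\mu_g),\qquad (gx)_k=x_{g^{-1}k},$$
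is nonsingular. Vaes and Wahl \cite{VW17} showed that it can be of type III only if $H^1(G,\ell^2(G))\neq\{0\}$. They constructed Bernoulli actions of type III$_1$ for a large class of groups with this property, and Bj\"orklund, Kosloff and Vaes \cite[Theorem D]{BKV19} did so for all of them. Two problems lie behind these existence theorems. One is to decide the ergodicity and type of a \emph{given} conservative Bernoulli action. The other is to list the types that a given group admits.

Most results on the first problem assume that
\begin{equation}\label{eq.bounded}
\sup_{g\in G}\Bigl|\log\frac{d\mu_g}{d\mu_e}(a)\Bigr|<\infty\quad\text{for a.e.\ }a\in X_0 .
\end{equation}
For $X_0=\{0,1\}$, this means that $\mu_g(0)$ stays away from $0$ and $1$. When $G$ is amenable, conservativeness then implies weak mixing \cite{Ko18,Da18,BV20}. For $G=\Z$, this holds even without \eqref{eq.bounded}, by \cite[Theorem A]{BV21}. Infinite amenable groups admit Bernoulli actions of every type \cite{KS20,BV20}.

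For nonamenable groups, the best general results are \cite[Theorems A and C]{BKV19} and \cite[Theorem C]{BV20}. Besides \eqref{eq.bounded}, they require a quantitative form of recurrence: strong conservativeness, or slow growth of the associated cocycle. Berendschot \cite[Theorem A]{Be22} proved weak mixing for the marginals $(1-t)\nu+t\mu_g$ when $t$ is strictly below the threshold for dissipativity. We remove all such recurrence assumptions. Under \eqref{eq.bounded} alone, we prove the following.
\begin{enumerate}
\item For every $G$, the action is either dissipative or weakly mixing; see Theorem \ref{thm.dichotomy}.
\item Suppose that $G$ is nonamenable, that the action is not dissipative and that $\mu$ is not equivalent to a measure $\nu^G$. Then the action is of type III$_\lambda$ for an explicit $\lambda\in(0,1]$. If $G$ has one end, it is of stable type III$_1$; see Theorem \ref{thm.type}.
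\end{enumerate}

In view of the case $G=\Z$, one would like these conclusions to hold for all conservative Bernoulli actions. We disprove each of them in Theorem \ref{thm.examples}. Let $G$ be a free group $\F_n$, $2\leq n<\infty$, or a \emph{surface group}, i.e.\ the fundamental group of a closed orientable surface of genus at least $2$.
\begin{itemize}
\item $G$ has a Bernoulli action with a two point base that is conservative but not ergodic.
\item $G$ has an ergodic Bernoulli action with a two point base that is of type II$_\infty$ and is not weakly mixing. For $G=\Z$, both properties are impossible by \cite{BKV19}.
\item $G$ has ergodic Bernoulli actions of type III$_\lambda$ for every $\lambda\in[0,1]$.
\end{itemize}
As far as we know, no ergodic Bernoulli action of type II$_\infty$ or III$_0$ was known for any nonamenable group, and none of type III$_\lambda$, $\lambda<1$, for a nonamenable group with one end.

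We do not obtain the list of types for every group. Proposition \ref{prop.noIII0} shows that it depends on more than the nonvanishing of $H^1(G,\ell^2(G))$: the group $\operatorname{SL}_3(\Z)*\Z$ admits all types II and III except III$_0$.

\section{Preliminaries and notations}

Write $f_g=d\mu_g/d\mu_e$. The Hellinger distance is given by $H^2(\nu,\nu')=\frac12\int(\sqrt{d\nu}-\sqrt{d\nu'})^2$. By \cite{Ka48}, two product measures with equivalent factors $\nu_k\sim\nu_k'$ are equivalent if and only if $\sum_kH^2(\nu_k,\nu'_k)<\infty$. So the Bernoulli action is nonsingular if and only if
\begin{equation}\label{eq.kakutani}
\sum_{k\in G}H^2(\mu_{gk},\mu_k)<\infty\quad\text{for all }g\in G .
\end{equation}
We always assume that $\mu$ is nonatomic. A nonsingular Bernoulli action is then essentially free; see \cite[Lemma 2.2]{BKV19} and \cite[Section 2.2]{BV20}.

The Radon--Nikodym cocycle $\om$ of a nonsingular action is defined by $\int\phi(gx)\om(g,x)\,d\mu(x)=\int\phi\,d\mu$. For a Bernoulli action,
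\begin{equation}\label{eq.RN}
\om(g,x)=\prod_{k\in G}\frac{f_{gk}(x_k)}{f_k(x_k)}\quad\text{a.e.}
\end{equation}
The conservative part of an essentially free action is the set where $\sum_g\om(g,x)=\infty$. The action is \emph{conservative} if this set is conull and \emph{dissipative} if it is null. The \emph{Maharam extension} is the action $g(x,s)=(gx,s+\log\om(g,x))$ on $X\times\R$. It is conservative if $G\actson X$ is; see \cite[Section 4]{VW17}.

The \emph{associated flow} of an ergodic action is the translation action of $\R$ on $L^\infty(X\times\R)^G$. The action is semifinite if this flow is $\R\actson\R$. It is of type III$_\lambda$, $0<\lambda<1$, if the flow is $\R\actson\R/\Z\log\lambda$, of type III$_1$ if the flow is trivial, and of type III$_0$ if the flow is not transitive. The action is \emph{weakly mixing} if its product with every ergodic probability measure preserving (pmp) action is ergodic. It is of \emph{stable type} III$_1$ if all these products are moreover of type III$_1$.

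The group $G$ has \emph{one end} if every subset $A\subset G$ with $|gA\triangle A|<\infty$ for all $g\in G$ is finite or cofinite.

\section{A criterion for weak mixing}

\begin{theorem}\label{thm.dichotomy}
Let $G$ be any countably infinite group. A nonsingular Bernoulli action of $G$ satisfying \eqref{eq.bounded} is either dissipative, or conservative and weakly mixing.
\end{theorem}

As in \cite{Ko18,Da18,BKV19}, we use a Hopf argument to compare the values of an invariant function at points that differ in one coordinate. The idea of replacing the ergodic theorem by averaging operators is due to \cite{BKV19}, where it requires strong conservativeness. The next lemma provides suitable operators for every conservative action. They consist of one random step, followed by a step of its time reversal.

\begin{lemma}\label{lem.kernels}
Let $G\actson(Z,\zeta)$ be a nonsingular action on a standard probability space such that $\sum_g\om(g,z)=\infty$ a.e. Call $z,z'$ \emph{comparable} if $\sup_g|\log\om(g,z)-\log\om(g,z')|<\infty$. After discarding a null set, there are probability measures $\kappa_n(\cdot,z)$ on $G$, depending measurably on $z$, with the following properties.
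\begin{enumerate}
\item $\int\sum_k\kappa_n(k,z)\phi(kz)\,d\zeta(z)=\int\phi\,d\zeta$ for all Borel functions $\phi\geq0$.
\item $\lim_n\int\kappa_n(k,z)\,d\zeta(z)=0$ for every $k\in G$.
\item If $z,z'$ are comparable, there is a $C$ such that $\kappa_n(k,z)\leq C\kappa_n(k,z')$ for all $n$ and $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the cocycle identity holds everywhere. Let $A_n$ be nonempty finite sets increasing to $G$. Put
$$S_n(z)=\sum_{g\in A_n}\om(g,z),\qquad R_n(z)=\sum_{h\in A_n}\frac1{S_n(h^{-1}z)},$$
$$\kappa_n(k,z)=\sum_{g,h\in A_n,\ h^{-1}g=k}\ \frac{\om(g,z)}{S_n(z)}\cdot\frac{1}{R_n(gz)\,S_n(h^{-1}gz)} .$$
Summing first over $h$ and then over $g$ gives $\sum_k\kappa_n(k,z)=1$. After the substitution $y=gz$, the left hand side of 1 becomes
$$\sum_{g,h\in A_n}\int\frac{\phi(h^{-1}y)\,d\zeta(y)}{S_n(g^{-1}y)R_n(y)S_n(h^{-1}y)}=\sum_{h\in A_n}\int\frac{\phi(h^{-1}y)}{S_n(h^{-1}y)}\,d\zeta(y)=\sum_{h\in A_n}\int\frac{\phi(z)\om(h,z)}{S_n(z)}\,d\zeta(z),$$
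which equals $\int\phi\,d\zeta$.

The same substitution shows that $a_n(z)=\sum_{g\in A_n}\om(g,z)/(S_n(z)R_n(gz))$ has integral $1$. We have $\kappa_n(k,z)\leq a_n(z)/S_n(kz)$, and $S_n(kz)\to\infty$ a.e. Hence $\kappa_n(k,\cdot)\to0$ in measure. Since $\kappa_n\leq1$, this proves 2.

Suppose that $\om(g,z)/\om(g,z')\in[C^{-1},C]$ for all $g$. Since $\om(g,lz)=\om(gl,z)/\om(l,z)$, replacing $z$ by $z'$ changes each $S_n(lz)$ and each $R_n(lz)$ by a factor of at most $C^2$. So 3 holds with constant $C^7$.
\end{proof}

Equip $Z=X\times\R$ with the probability measure $\zeta=\mu\times\frac12e^{-|s|}ds$. The logarithm of the Radon--Nikodym cocycle of the Maharam extension is then $\log\om(g,x)+|s|-|s+\log\om(g,x)|$. By \eqref{eq.bounded} and \eqref{eq.RN}, outside a null set,
\begin{equation}\label{eq.comparable}
\text{$(x,s)$ and $(\tilde x,\tilde s)$ are comparable if $x$ and $\tilde x$ differ in finitely many coordinates.}
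\end{equation}

\begin{proposition}\label{prop.hopf}
Let $G\actson(X,\mu)$ be a conservative Bernoulli action satisfying \eqref{eq.bounded}, and let $G\actson(Y,\eta)$ be pmp. Let $F:X\times\R\times Y\to[-1,1]$ be $G$-invariant and $1$-Lipschitz in the real variable. There is a Borel function $\rho:X_0\to\R$ such that, for every $k\in G$, the function
$$F\bigl(x,\,s-\rho(x_k)+\log f_k(x_k),\,y\bigr)$$
is essentially independent of $x_k$.
\end{proposition}

\begin{proof}
Choose finite sets $K_n\subset G$ such that the conditional expectation $F_n$ of $F$ given $(x|_{K_n},s,y)$ satisfies $\|F-F_n\|_1\leq2^{-n}$ with respect to $\zeta\times\eta$. Each $F_n$ is $1$-Lipschitz in $s$. Apply Lemma \ref{lem.kernels} to the Maharam extension, and pass to a subsequence of the kernels so that $\int\kappa_n(K_n,z)\,d\zeta\leq2^{-n}$. The functions
$$e_n(z,y)=\sum_g\kappa_n(g,z)\bigl(|F-F_n|(gz,gy)+2\cdot1_{K_n}(g)\bigr)$$
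have integral at most $3\cdot2^{-n}$, so $e_n\to0$ a.e.

For $a,b\in X_0$, put $\ell_g(a,b)=\log f_g(a)-\log f_g(b)$. This is bounded in $g$, so
$$r(a,b,z)=\sup\bigl\{t\in\R\bigm|\limsup_n\kappa_n(\{g\mid\ell_g(a,b)>t\},z)>0\bigr\}$$
is finite. It does not change when $z$ is replaced by a comparable point. By \eqref{eq.comparable} and Kolmogorov's zero-one law, it equals a number $r(a,b)$ for a.e.\ $z$. Write $x=(x_e,x')$. Using \eqref{eq.comparable} once more to change $x_e$ into $a$, we get $r(a,b,(a,x',s))=r(a,b)$ for a.e.\ $(a,b,x',s)$.

Take a generic $(a,b,x',s,y)$ and put $z=(a,x',s)$ and $z'=(b,x',s+r(a,b))$. Fix $\eps>0$ and let $O=\{g\mid|\ell_g(a,b)-r(a,b)|\leq\eps\}$. By the definition of $r$, we have $\limsup_n\kappa_n(O,z)>0$. For $g\in O$, the $X$-components of $gz$ and $gz'$ differ only in the coordinate $g$. By \eqref{eq.RN}, their real components differ by at most $\eps$. Since $F$ is invariant,
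$$|F(z,y)-F(z',y)|-\eps\leq|F-F_n|(gz,gy)+|F-F_n|(gz',gy)+2\cdot1_{K_n}(g).$$
Multiply by $\kappa_n(g,z)$ and sum over $g\in O$. As $z$ and $z'$ are comparable, we obtain
$$\kappa_n(O,z)\bigl(|F(z,y)-F(z',y)|-\eps\bigr)\leq e_n(z,y)+Ce_n(z',y)\to0 .$$
Therefore $F(a,x',s,y)=F(b,x',s+r(a,b),y)$ a.e. Fix a generic $b$ and put $\rho(a)=r(a,b)$. This proves the statement for $k=e$.

For general $k$, use $F(x,s,y)=F(k^{-1}x,s+\log\om(k^{-1},x),k^{-1}y)$. Here $(k^{-1}x)_e=x_k$, and $\log\om(k^{-1},x)+\log f_k(x_k)$ does not depend on $x_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.dichotomy}]
By \eqref{eq.bounded} and \eqref{eq.RN}, the conservative part is a tail event. So the action is dissipative or conservative. In the second case, let $G\actson Y$ be pmp and apply Proposition \ref{prop.hopf} to an invariant function on $X\times Y$. It is independent of every $x_k$, and so belongs to $L^\infty(Y)^G$.
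\end{proof}

\section{Nonamenable groups}

Let $\cL$ be the set of all Hellinger limits of sequences $\mu_{k_n}$ with $k_n\to\infty$ in $G$. Under \eqref{eq.bounded}, the densities of the elements of $\cL$ obey the same pointwise bounds as the $f_g$. Let $L<\R$ be the smallest closed subgroup such that $\log(d\nu/d\nu')$ is essentially constant modulo $L$ for all $\nu,\nu'\in\cL$.

\begin{theorem}\label{thm.type}
Let $G$ be nonamenable. Let $G\actson(X,\mu)$ be a nonsingular Bernoulli action that satisfies \eqref{eq.bounded} and is not dissipative.
\begin{enumerate}
\item After replacing $\mu$ by an equivalent product measure, we have $\mu_g\in\cL$ for all $g$. Then $\log\om(g,x)=\chi(g)$ modulo $L$ for a homomorphism $\chi:G\to\R/L$. For every pmp action $G\actson Y$,
$$L^\infty(X\times\R\times Y)^G=L^\infty(\R/L\times Y)^G,$$
where $G$ acts on $\R/L$ by translation through $\chi$.
\item If $L=\{0\}$, then $\mu\sim\nu^G$ for some $\nu$ and the action is of type II$_1$. If $L=\R$, it is of stable type III$_1$. If $L=a\Z$ with $a>0$, it is of type III$_\lambda$ with $\lambda=\exp(-a/|\chi(G)|)$, read as $1$ when $\chi(G)$ is infinite.
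\item If $G$ has one end, then $L=\{0\}$ or $L=\R$.
\end{enumerate}
\end{theorem}

Limit values of the marginals also determine the type in \cite{BKV19,BV20}. We obtain enough of them from the classical Royden decomposition.

\begin{lemma}\label{lem.limits}
If $G$ is nonamenable and \eqref{eq.kakutani} holds, then $\cL\neq\emptyset$ and $\sum_gH^2(\mu_g,\cL)<\infty$.
\end{lemma}

\begin{proof}
Choose a finite symmetric set $S\subset G$ such that $(Pu)(g)=|S|^{-1}\sum_{s\in S}u(sg)$ has norm less than $1$ on $\ell^2(G)$. The corresponding random walk $(w_n)$ is transient. Let $u$ be a bounded function from $G$ to a Hilbert space, with $\sum_g\|u(sg)-u(g)\|^2<\infty$ for $s\in S$. Then $v=(1-P)^{-1}(u-Pu)$ is square summable, and $u-v$ is bounded and harmonic. By transience and martingale convergence, $u(w_ng)$ converges in norm almost surely, and
$$u(g)-v(g)=\mathbb E\bigl(\lim_nu(w_ng)\bigr).$$
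Taking $u(g)=\sqrt{f_g}$ shows that $\mu_{w_ng}$ converges almost surely to an element of $\cL$. Now take $u(g)=H(\mu_g,\cL)$. The limit is then $0$, so $u=v\in\ell^2(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.type}]
1. By Lemma \ref{lem.limits}, there are $\nu_g\in\cL$ with $\sum_gH^2(\mu_g,\nu_g)<\infty$. Replacing $\mu_g$ by $\nu_g$ preserves the measure class, the set $\cL$ and condition \eqref{eq.bounded}. The logarithm of each factor in \eqref{eq.RN} is then constant modulo $L$. This gives $\chi$ and the inclusion $\supset$.

By convolution in the real variable, it suffices to prove the other inclusion for a function $F$ as in Proposition \ref{prop.hopf}. Let $\rho$ be given by that proposition. Let $N$ be the closed group of all $t\in\R$ such that $F(x,s+t,y)=F(x,s,y)$ a.e. We claim that for every $\nu\in\cL$, the function $\gamma=\rho-\log(d\nu/d\mu_e)$ is essentially constant modulo $N$.

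Take $k_n\to\infty$ such that $\mu_{k_n}\to\nu$ and $\gamma_n=\rho-\log f_{k_n}\to\gamma$ a.e. Let $x^{n,a}$ be the point obtained from $x$ by changing its coordinate $k_n$ into $a$. The map $(a,x)\mapsto x^{n,a}$ sends $\mu_{k_n}\times\mu$ to $\mu$. Approximating $F$ by functions of finitely many coordinates, we get that $F(x^{n,a},s,y)\to F(x,s,y)$ in $L^1(\nu\times\zeta\times\eta)$. Along a subsequence, the convergence holds for a.e.\ $(a,x,y)$, locally uniformly in $s$ by the Lipschitz property. Since $F(x^{n,a},s-\gamma_n(a),y)$ does not depend on $a$, neither does its limit $F(x,s-\gamma(a),y)$. This proves the claim.

Applying the claim to two elements of $\cL$ gives $L\subset N$. Applying it to $\nu=\mu_k$ and using Proposition \ref{prop.hopf} shows that $F$ does not depend on $x_k$. So $F\in L^\infty(\R/L\times Y)$.

2. If $L=\{0\}$, then $\cL$ has one element. The other assertions follow from 1.

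3. Suppose that $L\neq\R$. For a.e.\ $(a,b)$, the function $k\mapsto\ell_k(a,b)=\log f_k(a)-\log f_k(b)$ is bounded and takes values in the discrete group $L$. So it takes finitely many values. By \eqref{eq.kakutani}, the sum $\sum_k(\sqrt{f_{gk}(a)}-\sqrt{f_k(a)})^2$ is finite for a.e.\ $a$. Together with \eqref{eq.bounded}, this gives $\ell_{gk}(a,b)-\ell_k(a,b)\to0$ as $k\to\infty$. So every level set $A$ of our function satisfies $|gA\triangle A|<\infty$ for all $g$. Since $G$ has one end, one of these sets is cofinite. Thus $f_k(a)/f_k(b)$ converges for a.e.\ $(a,b)$. It follows that $\cL$ has one element and that $L=\{0\}$.
\end{proof}

\section{Free products and surface groups}

\begin{theorem}\label{thm.examples}
Let $G$ be a surface group, or a free product $\Lambda*\Z$ with $\Lambda$ countably infinite.
\begin{enumerate}
\item $G$ admits a nonsingular Bernoulli action with a two point base that is essentially free and conservative, and has exactly two ergodic components.
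\item $G$ admits a nonsingular Bernoulli action with a two point base that is essentially free, ergodic, of type II$_\infty$ and not weakly mixing.
\item Let $G$ be a surface group or $G=\F_n$ with $2\leq n<\infty$. The associated flow of any ergodic nonsingular Bernoulli action of $\Z$ is also the associated flow of an ergodic nonsingular Bernoulli action of $G$. In particular, every type III$_\lambda$, $\lambda\in[0,1]$, occurs.
\end{enumerate}
\end{theorem}

We construct Bernoulli actions that admit an equivariant map to the vertex set of a tree. To see the idea, think of $X$ as the space of orientations of a tree, as in \cite[Section 10]{AIM19}. A vertex can be recovered from the orientation that points to it. After finitely many edges are reversed, the orientation usually points to no vertex, and nonsingularity forces such defective configurations to have positive measure. We show that a small perturbation of the cocycle lets remote vertices take over these configurations, while the sets of configurations belonging to different vertices stay disjoint.

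\subsection{A compactification of the tree}\label{sec.tree}

We treat two situations together. In each of them we have countable $G$-sets $V$ and $\cC$, and compact spaces $B_c$, $c\in\cC$, called \emph{pieces}.

\begin{itemize}
\item[(a)] $G$ acts without inversions on a tree with at least one edge. There are finitely many orbits of edges, the edge stabilizers are trivial and the vertex stabilizers are infinite. Here $V$ is the set of vertices, $\cC$ is the set of edges, and $B_c$ consists of the two endpoints of $c$.
\item[(b)] $G$ is a surface group, and we fix one or two disjoint, nonisotopic, essential simple closed curves. Here $V$ is the set of their lifts to the universal cover, and $\cC$ is the set of complementary regions of these lifts. Give the complement of the curves a complete hyperbolic metric of finite area. Each $c\in\cC$ becomes a hyperbolic plane on which its stabilizer $G_c$ acts as a lattice. Let $B_c$ be its circle at infinity, with a visual metric. The lifts adjacent to $c$ are identified with the parabolic fixed points in $B_c$.
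\end{itemize}

Join each $c\in\cC$ to all $v\in V\cap B_c$ by an edge of length $1/2$. This gives a tree $T$ with metric $d$. The stabilizers $G_v$, $v\in V$, are infinite, and $G_v\cap G_{v'}=\{e\}$ if $v\neq v'$.

Let $B$ be the union of the pieces, glued along $V$, together with the ends of $T$. When we speak of a geodesic $[\al,\be]\subset T$ with $\al,\be\in B$, a point of $B_c\setminus V$ stands for the vertex $c$. Define $\pi_c:B\to B_c$ as the identity on $B_c$, sending every other $\be$ to the neighbor of $c$ on $[c,\be]$. Give $B$ the weakest topology that makes all $\pi_c$ continuous. It is the inverse limit of the finite connected unions of pieces, so it is compact and metrizable. (This is the usual description of a Bowditch boundary \cite{Bo12}.)

Let $\cA$ be the algebra of real functions $\Phi(\pi_{c_1},\ldots,\pi_{c_m})$ with $\Phi$ Lipschitz. It is $G$-invariant, dense in $C(B,\R)$ and closed under composition with Lipschitz functions. So it contains functions with prescribed constant values on finitely many disjoint closed sets. For a function $\theta$ on $B$ or on $V$, write
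$$\theta_k(\be)=\theta(k^{-1}\be),\qquad\|\theta\|_{v,v'}^2=\sum_{k\in G}|\theta_k(v)-\theta_k(v')|^2\quad(v,v'\in V).$$
These seminorms are invariant under translation of $\theta$.

For one edge $(v,c)$ in each $G$-orbit of edges of $T$, choose $v'\in V\cap B_c$ with $v'\neq v$. The translates of these finitely many pairs $(v,v')$ are called \emph{steps}. Fix a base point $p\in V$.

\begin{lemma}\label{lem.geometry}
\begin{enumerate}
\item $\|\theta\|_{v,v'}<\infty$ for all $\theta\in\cA$ and $v,v'\in V$.
\item There is a compact set $Q\subset B\times B$, disjoint from the diagonal, such that for all $\al\neq\be$ some $g\in G$ satisfies $(g\al,g\be)\in Q$. If $\be\notin V$, there are infinitely many such $g$.
\item Every proper closed subset of $B$ has a translate in every nonempty open subset of $B$.
\item Given a finite set $W$ and $N\geq 2$, there are geodesics $\gamma_w$, $w\in W$, each starting at $p$ and consisting of $N$ steps, such that $g\gamma_w\cap g'\gamma_{w'}$ has length less than $4$ whenever $(g,w)\neq(g',w')$.
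\end{enumerate}
\end{lemma}

\begin{proof}
1. By the triangle inequality, we may assume that $v,v'$ lie in one piece. Then $\pi_c(gv)=\pi_c(gv')$ unless $gv,gv'\in B_c$. So it suffices to show that
\begin{equation}\label{eq.circle}
\sum_{g\in G_c}\operatorname{dist}_{B_c}(gv,gv')^2<\infty\quad\text{for distinct }v,v'\in V\cap B_c .
\end{equation}
This is trivial in case (a). In case (b), use the upper half plane with $v=0$ and $v'=\infty$. Seen from a point $z_0$, the distance between $gv$ and $gv'$ is comparable to $\operatorname{Im}z/|z|$, where $z=g^{-1}z_0$. The orbit of $z_0$ is uniformly discrete, and $\operatorname{Im}z$ is bounded on it because $\infty$ is a cusp. So the terms with $|z|\geq1$ add up to at most a multiple of the Euclidean integral of $|z|^{-2}$ over a region $\{|z|\geq1/2,\ 0<\operatorname{Im}z\leq C\}$, which is finite. The map $z\mapsto-1/z$ takes care of the other terms.

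2. Let $c$ run through representatives of $G\backslash\cC$. In case (a), let $Q_c$ be the set of pairs of distinct points of $B_c$. In case (b), choose a compact subset of the hyperbolic plane $c$ that projects onto the complement of small cusp neighborhoods. Let $Q_c$ be the set of endpoint pairs of the geodesics meeting it. Every geodesic meets a translate of this compact set, and it meets infinitely many translates if one of its endpoints is not parabolic. Put $Q=\bigcup_c(\pi_c\times\pi_c)^{-1}(Q_c)$. Distinct $\al,\be$ have distinct images under some $\pi_c$. If $\be\in B_c\setminus V$, we can take this $c$. If $\be$ is an end, there are infinitely many such $c$. The assertion follows.

3. Every nonempty open set contains infinitely many points of $V$, and hence all points of $B$ beyond some edge of $T$. The action on $T$ is minimal, since it is cocompact and $T$ has no leaves. It preserves no end and no line. So there is a hyperbolic element whose repelling and attracting ends lie in two prescribed half-trees. A high power of such an element does the job.

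4. Build the geodesics one step at a time, so that their subsegments consisting of two steps lie in pairwise distinct $G$-orbits of unoriented segments. This is possible because a step has trivial stabilizer and infinitely many geodesic continuations. If $g\gamma_w\cap\gamma_{w'}$ has length at least $4$, it contains two such subsegments with distinct midpoints. Then $w=w'$ and $g$ preserves both subsegments. So $g$ fixes two points of $V$, and $g=e$.
\end{proof}

\subsection{Partitioning a Bernoulli action into product sets}

\begin{proposition}\label{prop.partition}
In cases (a) and (b), there is a nonsingular Bernoulli action $G\actson(X,\mu)$ with $X=\{\pm1\}^G$ and $\mu$ nonatomic, and a partition $X=\bigsqcup_{v\in V}U_v$ up to a null set, such that $gU_v=U_{gv}$. Moreover, there are probability measures $\sigma_v\sim\mu|_{U_v}$ with $g\sigma_v=\sigma_{gv}$, such that $G_v\actson(U_v,\sigma_v)$ is a pmp Bernoulli action.
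\end{proposition}

For $t\in\R$, let $\bar t$ be the nearest point of $[-1,1]$. Define a probability measure $m_t$ on $\{\pm1\}$ by $m_t(\pm1)=\sin^2(\pi(1\pm\bar t)/4)$. It has full support if $|t|<1$, and it is the Dirac mass at the sign of $t$ otherwise. Also,
\begin{equation}\label{eq.m}
H(m_t,m_{t'})\leq|t-t'|,\qquad m_t(\mp1)\leq|t\mp1|^2 .
\end{equation}

Let $\cD$ be the Fr\'echet space of all $\theta:V\to\R$ such that $\theta(p)=0$ and all the seminorms $\|\theta\|_{v,v'}$ are finite. By dominated convergence, the map $\theta\mapsto\bar\theta$ is continuous on $\cD$. Fix a square summable family $\eps_k\in(0,1)$, $k\in G$. For $\theta\in\cD$, $v\in V$ and a finite set $K\subset G$, define
$$\mu^\theta=\prod_km_{(1-\eps_k)\bar\theta_k(p)},\qquad\sigma_v^\theta=\prod_km_{\theta_k(v)},\qquad\lambda_K^\theta=\prod_{k\in K}m_0\times\prod_{k\notin K}m_{\theta_k(p)},$$
and put $U_v^\theta=\supp\sigma_v^\theta$.

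By \eqref{eq.m}, the Bernoulli action on $(X,\mu^\theta)$ is nonsingular. The measure $\mu^\theta$ is nonatomic, since its factors indexed by $G_p$ equal $m_0$. By \eqref{eq.m} and Kakutani's theorem, $\sigma_v^\theta$ and $\lambda_K^\theta$ are equivalent to the restrictions of $\mu^\theta$ to their supports. By the Borel--Cantelli lemma, $\bigcup_K\supp\lambda_K^\theta$ is $\mu^\theta$-conull. Finally, $g\sigma_v^\theta=\sigma^\theta_{gv}$, and $G_v\actson(X,\sigma_v^\theta)$ is a pmp Bernoulli action.

Let $\cS_0$ be the set of all $\theta\in\cA$ with $|\theta|\leq1$ and $\theta(p)=0$ such that
$$\text{for all distinct $\al,\be\in B$, there is a $k\in G$ with }\{\theta_k(\al),\theta_k(\be)\}=\{-1,1\}.$$
We view $\cS_0$ as a subset of $\cD$ and put $\Psi_K(\theta)=\sum_{v\in V}\lambda_K^\theta(U_v^\theta)$.

Each term of $\Psi_K$ is lower semicontinuous on $\cD$. Indeed, it is a product over $k\in G$ of lower semicontinuous factors in $[0,1]$. For $k\notin K$, the factor is at least $1-|\theta_k(p)-\theta_k(v)|^2$. So far tails of the product are uniformly close to $1$ near a given $\theta$.

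The proposition follows from the next lemma, which is proved in Section \ref{sec.perturb}.

\begin{lemma}\label{lem.dense}
Let $K\subset G$ be finite and $\eps>0$. Every neighborhood of an element of $\cS_0$ contains a $\theta''\in\cS_0$ with $\Psi_K(\theta'')>1-\eps$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop.partition}]
We first check that $\cS_0\neq\emptyset$. Cover $Q$ by finitely many sets $A_i\times A_i'$, where $A_i,A_i'$ are disjoint closed sets whose union is not $B$. By Lemma \ref{lem.geometry}, there are $g_i\in G$ such that the sets $g_i(A_i\cup A'_i)$ are disjoint and do not contain $p$. Take $\theta\in\cA$ equal to $1$ on all $g_iA_i$, to $-1$ on all $g_iA_i'$ and to $0$ at $p$. Then $\bar\theta\in\cS_0$.

Let $\cS$ be the closure of $\cS_0$ in $\cD$. For $\theta\in\cS$ and $v\neq v'$, the square summable function $k\mapsto\theta_k(v)-\theta_k(v')$ has supremum norm $2$, because this property passes to $\ell^2$-limits. The supremum is attained, so $U_v^\theta\cap U_{v'}^\theta=\emptyset$.

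By Lemma \ref{lem.dense}, lower semicontinuity and Baire's theorem, there is a $\theta\in\cS$ such that $\Psi_K(\theta)=1$ for all $K$. Then $\bigcup_vU_v^\theta$ is $\mu^\theta$-conull.
\end{proof}

\subsection{Proof of Lemma \ref{lem.dense}}\label{sec.perturb}

Multiply the given element of $\cS_0$ by a number slightly larger than $1$, chosen so that the resulting function $\theta$ does not take the values $\pm1$ on $V$. Fix $0<\eps<1/3$. It suffices to find $\theta''\in\cS_0$ arbitrarily close to $\bar\theta$ with $\Psi_K(\theta'')\geq(1-\eps)(1-9\eps^2)$. Write $\lambda=\lambda_K^\theta$ and $U_v=U_v^\theta$.

Call $k\in G$ a \emph{witness} for $(\al,\be)$ if one of $\theta_k(\al),\theta_k(\be)$ is larger than $1$ and the other is smaller than $-1$. This is an open condition on $(\al,\be)$, and every pair of distinct points has a witness. Finitely many witnesses suffice for all pairs in $Q$. So by Lemma \ref{lem.geometry}, the pair $(p,\be)$ has infinitely many witnesses if $\be\notin V$.

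\medskip\noindent
{\bf Step 1. Choice of finitely many defective patterns.}
We find finite sets $V_0\subset V$ and $\Gamma,D\subset G$, a set $W\subset\{\pm1\}^D$ and a number $0<\delta<\eps$ with the following properties. Here $[w]$ denotes the cylinder set of $w\in W$.
\begin{itemize}
\item[(W1)] For all $w\in W$ and $\be\in B$, there is a $k\in D$ with $w_k\theta_k(\be)<-1$.
\item[(W2)] Let $w,w'\in W$ and $g\in G$ with $(g,w')\neq(e,w)$. There is a $k\in D$ such that either $k\in gD$ and $w'_{g^{-1}k}=-w_k$, or $k\notin gD$ and $w_k\theta_k(gp)<-1-\delta$.
\item[(W3)] For all $g\in\Gamma$, we have $g^{-1}K\subset D$ and $\sum_{k\notin D}|\bar\theta_k(g^{-1}p)-\bar\theta_k(p)|^2<\eps^2$.
\item[(W4)] $\sum_{v\in V_0}\lambda(U_v)+\sum_{g\in\Gamma}\sum_{w\in W}\lambda(g[w])>1-\eps$.
\end{itemize}

Since $\lambda\ll\mu^\theta$, the stabilizer of $\lambda$-a.e.\ point is trivial. Choose $V_0$ and a compact set $A_0\subset\supp\lambda\setminus\bigcup_vU_v$ of points with trivial stabilizer, such that $\sum_{v\in V_0}\lambda(U_v)+\lambda(A_0)>1-\eps$.

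For every $(x,\be)\in A_0\times B$, there is a $k$ with $x_k\theta_k(\be)<-1$. For $\be\in V$, this holds because $x\notin U_\be$. For $\be\notin V$, take a witness $k\notin K$ for $(p,\be)$ and note that $x_k$ is the sign of $\theta_k(p)$. By compactness, there are $0<\delta<\eps$ and a finite set $D_0$ such that we can always take $k\in D_0$ with $x_k\theta_k(\be)<-1-\delta$.

Put $\Gamma=D_0K^{-1}\cup\{e\}$. Let $x,x'\in A_0$ and $g\notin\Gamma$, and choose $k\in D_0$ for the pair $(x,gp)$. Since $g^{-1}k\notin K$, the coordinate $x'_{g^{-1}k}$ is the sign of $\theta_k(gp)$. So
\begin{equation}\label{eq.far}
x_k\theta_k(gp)<-1-\delta\quad\text{and}\quad(gx')_k=-x_k .
\end{equation}
In particular, $gA_0\cap A_0=\emptyset$ for $g\notin\Gamma$. The orbit equivalence relation on $A_0$ thus has finite classes. It has a Borel transversal $A_1$, and $A_0\subset\Gamma A_1$. Choose a compact set $A\subset A_1$ with $\sum_{v\in V_0}\lambda(U_v)+\lambda(\Gamma A)>1-\eps$.

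For $g\neq e$, the compact sets $A$ and $gA$ are disjoint. Take $D\supset D_0$ so large that (W3) holds and that, for $g\in\Gamma\setminus\{e\}$, every point of $A$ differs from every point of $gA$ somewhere on $D\cap gD$. Let $W$ be the set of restrictions to $D$ of the points of $A$. Then (W1) and (W4) hold. Property (W2) follows from the choice of $D$ if $g\in\Gamma$, and from \eqref{eq.far} if $g\notin\Gamma$.

\medskip\noindent
{\bf Step 2. The perturbation.}
For every step $(v,v')$, with piece $B_c$, we make the following choices. They can be made equivariantly, since steps have trivial stabilizer. Choose a Lipschitz function $\phi_{v,v'}$ of $\pi_c$ that equals $0$ at $v$ and $1$ at $v'$. Choose a finite set $E_0(v,v')$ containing a witness for every pair in the compact set $\pi_c^{-1}(v)\times\pi_c^{-1}(v')$. For $i\geq1$, add finitely many $k$ with $\theta_k(v)\neq\theta_k(v')$ to obtain a set $E_i(v,v')$ outside which $k\mapsto\theta_k(v)-\theta_k(v')$ has $\ell^2$-norm less than $2^{-i-1}\delta$.

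Since $\theta$ depends on finitely many $\pi_c$, there is an integer $R\geq4$ such that
\begin{itemize}
\item $d(kp,[\al,\be])\leq R$ whenever $\theta_k(\al)\neq\theta_k(\be)$;
\item $d(kp,v)\leq R$ for all steps $(v,v')$, all $i$ and all $k\in E_i(v,v')$;
\item $d(kp,p)\leq R$ for all $k\in D$.
\end{itemize}

Let $n\geq15R$ be a large integer. Take geodesics $\gamma_w$, $w\in W$, of $8n$ steps as in Lemma \ref{lem.geometry}. Fix $w$ and let $p=v_0,v_1,\ldots,v_{8n}=q_w$ be the points of $V$ on $\gamma_w$. For $\be\in B$, let $t_w(\be)\in[0,8n]$ be the distance from $p$ to the projection of $\be$ on $\gamma_w$. Note that $[\al,\be]\cap\gamma_w$ has length $|t_w(\al)-t_w(\be)|$. Put $\phi_j=\phi_{v_j,v_{j+1}}$ and
$$P_w=D\cup\bigcup_{j=0}^{8n-1}E_{\min\{j+1,\,8n-j\}}(v_j,v_{j+1}).$$
By the triangle inequality,
\begin{equation}\label{eq.tail}
\sum_{k\notin P_w}|\theta_k(p)-\theta_k(q_w)|^2<\delta^2 .
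\end{equation}
Let $P_w^-$ and $P_w^+$ consist of the $k\in P_w$ with $t_w(kp)\leq15R$ and with $t_w(kp)\geq8n-15R$, respectively. Let $P_w^0$ be the rest of $P_w$. The sizes of $P_w^\pm$ are bounded independently of $n$.

For $k\in P_w$, define a function $\rho_{w,k}\in\cA$ and a closed set $Z_{w,k}\subset B$ by
\begin{align*}
k\in P_w^-:&\quad\rho_{w,k}=\frac{b_k-\theta_k(q_w)}{n}\sum_{j=5n}^{6n-1}\phi_j, &&Z_{w,k}=\{4n+1\leq t_w\leq7n\},\\
k\in P_w^+:&\quad\rho_{w,k}=\frac{\theta_k(q_w)-\theta_k(p)}{n}\sum_{j=2n}^{3n-1}(1-\phi_j), &&Z_{w,k}=\{n\leq t_w\leq4n-1\},\\
k\in P_w^0:&\quad\rho_{w,k}=0, &&Z_{w,k}=\{q_w\},
\end{align*}
where $b_k=2w_k$ if $k\in D$ and $b_k=\theta_k(p)$ otherwise. Put
$$\theta'(\be)=\theta(\be)+\sum_{w\in W}\sum_{k\in P_w}\rho_{w,k}(k\be),\qquad Z=\bigcup_{w\in W}\bigcup_{k\in P_w}k^{-1}Z_{w,k}.$$
The functions $\rho_{w,k}$ make $q_w$ compatible with the pattern $w$ near the two ends of $\gamma_w$. In Step 4 we give the marginals full support on $Z$, which removes the remaining conflicts.

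We have $\rho_{w,k}(kp)=0$, so $\theta'(p)=0$. If $v,v'$ lie in one piece, the functions $k\mapsto\phi_j(k^{-1}v)-\phi_j(k^{-1}v')$ have disjoint supports and uniformly bounded $\ell^2$-norms. Hence $\|\rho_{w,k}\|_{v,v'}=O(n^{-1/2})$. The number of nonzero $\rho_{w,k}$ is bounded, so $\theta'\to\theta$ in $\cD$ as $n\to\infty$.

\medskip\noindent
{\bf Step 3. Distinct points remain separated.}
Call $k$ a \emph{safe witness} for $(\al,\be)$ if $\al,\be\notin kZ$ and if one of $\theta'_k(\al),\theta'_k(\be)$ is larger than $1$ and the other is smaller than $-1$. We prove that every pair of distinct points has a safe witness.

A \emph{track} is a pair $\tau=(g,w)\in G\times W$. Translating by $g$, we define $\gamma_\tau=g\gamma_w$, $q_\tau=gq_w$, $t_\tau=t_w(g^{-1}\,\cdot\,)$, $P_\tau=gP_w$, and likewise $P_\tau^\pm$ and $P_\tau^0$. For $k\in P_\tau$, put $\rho_{\tau,k}=\rho_{w,g^{-1}k}(g^{-1}\,\cdot\,)$ and $Z_{\tau,k}=gZ_{w,g^{-1}k}$. Then
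\begin{equation}\label{eq.tracks}
\theta_k'=\theta_k+\sum_{\tau:\,k\in P_\tau}\rho_{\tau,k},\qquad kZ=\bigcup_{\tau:\,k\in P_\tau}Z_{\tau,k}.
\end{equation}
Distinct tracks overlap in length less than $4$. We say that $\tau$ \emph{disturbs} $(k,\be)$ if
$$k\in P_\tau^-\text{ and }t_\tau(\be)>4n,\quad\text{or}\quad k\in P_\tau^+\text{ and }t_\tau(\be)<4n,\quad\text{or}\quad k\in P_\tau^0\text{ and }\be=q_\tau .$$
A track that does not disturb $(k,\be)$ contributes nothing at $\be$ to either formula in \eqref{eq.tracks}. We use three observations.
\begin{itemize}
\item[(D1)] If $\tau$ disturbs $(k,\be)$, then $d(kp,\gamma_\tau)\leq R$ and $|t_\tau(kp)-t_\tau(\be)|\geq15R$. So $[kp,\be]$ has length at least $15R$, and its part at distance between $R$ and $15R$ from $kp$ lies in $\gamma_\tau$.
\item[(D2)] If $k\in P_\tau$ and $|t_\tau(kp)-t_\tau(\be)|\geq2R$, then no track other than $\tau$ disturbs $(k,\be)$. Indeed, by (D1), such a track would overlap $\tau$ in length at least $R$.
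\item[(D3)] If $\tau=(g,w)$ and $k\in P_\tau^-$, then $q_\tau\notin kZ$. Moreover, $\theta_k'(q_\tau)$ equals $2w_{g^{-1}k}$ if $k\in gD$, and $\theta_k(gp)$ otherwise. This follows from (D2).
\end{itemize}

Suppose that $\al\neq\be$ have no safe witness. Call a track \emph{long} if it overlaps $[\al,\be]$ in length at least $7R$.

\medskip\noindent
\emph{Claim. If $\tau$ is long, then one of $\al,\be$ equals $q_\tau$, and $t_\tau<7R$ at the other one.}

\medskip
Write $\tau=(g,w)$, $s=t_\tau(\al)$ and $t=t_\tau(\be)$. By symmetry, assume that $t-s\geq7R$. For every integer $j\in[s+3R,t-3R]$, the corresponding step of $\gamma_\tau$ provides a witness $k\in P_\tau$ for $(\al,\be)$ with $|t_\tau(kp)-j|\leq R$. This witness is not safe. By (D2), the track $\tau$ itself must disturb $(k,\al)$ or $(k,\be)$.

If $t\leq4n$, this is impossible, since $k\notin P_\tau^+$. If $s\geq4n$, take $j$ maximal. Then $k\notin P_\tau^-$, and $k\in P_\tau^+$ in case $\be=q_\tau$, so it is again impossible. Hence $s<4n<t$. We can then take $j$ with $|j-4n|\leq4R$. This gives $k\in P_\tau^0$, and therefore $\be=q_\tau$.

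Suppose that $s\geq7R$. The step with $j=3R$ provides a witness $k\in P_\tau$ for $(gp,\al)$ with $2R\leq t_\tau(kp)\leq4R$. Thus $k\in P_\tau^-\setminus gD$. By (D2) and because $s<4n$, no track disturbs $(k,\al)$. By (D3), $k$ is then a safe witness for $(\al,\be)$. This contradiction proves the claim.

\medskip
Take any witness $k$ for $(\al,\be)$. Some track disturbs $(k,\al)$ or $(k,\be)$. Since $d(kp,[\al,\be])\leq R$, this track is long by (D1). After translating and exchanging $\al$ and $\be$ if necessary, it is $\tau=(e,w)$, with $\be=q_w$ and $t_\tau(\al)<7R$.

Now let $k\in D$. By (D3), $\theta_k'(\be)=2w_k$ and $\be\notin kZ$. Also, $d(kp,[\al,\be])\leq8R$. By (D1), every track that disturbs $(k,\al)$ is therefore long. It is not $\tau$, because $k\in P_\tau^-$ and $t_\tau(\al)<4n$. Two long tracks with the same endpoint overlap in length at least $7R$, and so coincide. By the claim, there is thus at most one track $\tau'$ that disturbs any $(k,\al)$ with $k\in D$, and it satisfies $q_{\tau'}=\al$ and $t_{\tau'}(\be)<7R$.

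If there were no such track, (W1) would provide a safe witness. So $\tau'=(g,w')$ exists. Since $\tau'\neq\tau$, we have $|t_{\tau'}(p)-t_{\tau'}(\be)|<4$. Hence $t_{\tau'}(kp)<9R$ for all $k\in D$. Take $k\in D$ as in (W2). If $k\in P_{\tau'}$, then $k\in P_{\tau'}^-$, and (D3) gives $\al\notin kZ$ and $w_k\theta_k'(\al)<-1$. If $k\notin P_{\tau'}$, then no track disturbs $(k,\al)$, we have $k\notin gD$, and \eqref{eq.tail} gives $|\theta_k(\al)-\theta_k(gp)|<\delta$. Again $\al\notin kZ$ and $w_k\theta'_k(\al)<-1$. In both cases $k$ is a safe witness, which is a contradiction.

\medskip\noindent
{\bf Step 4. Conclusion.}
By Step 3 and the compactness of $Q$, there is a neighborhood $Z'$ of $Z$ such that every pair $(\al,\be)\in Q$ has a safe witness $k$ with $\al,\be\notin kZ'$. By translation, the same holds for every pair of distinct points. Choose $\psi\in\cA$ with $0\leq\psi\leq1$, equal to $1$ on $Z$ and to $0$ outside $Z'$. For $0<r<1$, put
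$$\theta''=(1-r\psi)\,\overline{\theta'} .$$
Then $\theta''\in\cS_0$ and $|\theta''|<1$ on $Z$. Write $\lambda''=\lambda_K^{\theta''}$ and $U''_v=U_v^{\theta''}$.

Take first $n$ large and then $r$ small. Then $\theta''$ is as close to $\bar\theta$ as we wish, and $\|\theta''-\overline{\theta'}\|_{p,q_w}<\eps$ for all $w$. By lower semicontinuity, we may assume that (W3) and (W4) hold for $\theta''$, $\lambda''$ and $U_v''$. For large $n$, the vertices $gq_w$, $(g,w)\in\Gamma\times W$, lie outside $V_0$. They are also distinct, because two of these tracks with the same endpoint would have a long overlap.

Fix $w\in W$ and let $J=\{k\notin D\mid|\theta''_k(q_w)|=1\}$. Let $k\in J$, so that $q_w\notin kZ$ and in particular $k\notin P_w^0$. For every track $\tau\neq(e,w)$ with $k\in P_\tau$, we have $q_w\notin Z_{\tau,k}$ and $|t_\tau(p)-t_\tau(q_w)|<4$. Hence $\rho_{\tau,k}(p)=\rho_{\tau,k}(q_w)$. By \eqref{eq.tracks}, the difference $\theta'_k(p)-\theta'_k(q_w)$ is therefore $0$ if $k\in P_w^\pm$, and it equals $\theta_k(p)-\theta_k(q_w)$ if $k\notin P_w$. Together with \eqref{eq.tail} and (W3), this gives
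$$\sum_{k\in J}|\theta_k''(g^{-1}p)-\theta_k''(q_w)|^2\leq9\eps^2\quad\text{for all }g\in\Gamma .$$

For $k\in D$, the sign of $\theta_k''(q_w)$ is $w_k$, by (D3). So a point $x\in g[w]$ belongs to $U''_{gq_w}$ as soon as $x_{gk}=\theta_k''(q_w)$ for all $k\in J$. Under $\lambda''$, these coordinates $x_{gk}$ are independent of the event $g[w]$ and have distribution $m_{\theta''_k(g^{-1}p)}$. By \eqref{eq.m},
$$\lambda''(U''_{gq_w})\geq(1-9\eps^2)\,\lambda''(g[w]).$$
Summing over $(g,w)\in\Gamma\times W$ and using (W4), we find $\Psi_K(\theta'')\geq(1-\eps)(1-9\eps^2)$. \qed

\subsection{Proof of Theorem \ref{thm.examples}}

For part 3, we need to extend a Bernoulli action from $G_p$ to $G$.

\begin{lemma}\label{lem.extend}
In case (a) or (b), assume that $G_p$ is infinite cyclic with generator $h$. Let $(\nu_n)_{n\in\Z}$ be the marginals of a nonsingular Bernoulli action of $\Z$. There is a nonsingular Bernoulli action of $G$ whose marginals satisfy $\eta_{h^n}=\nu_n$ for $n\in\Z$, and $\eta_{hg}=\eta_g$ for $g\notin G_p$.
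\end{lemma}

\begin{proof}
On the union of the sets $B_c\setminus\{p\}$ with $p\in B_c$, choose a real function $u$ with $u(h\be)=u(\be)-1$. In case (a), this is possible because $G_p$ acts freely on this set. In case (b), take on each of the two circles through $p$ a projective coordinate in which $p=\infty$. For $v\in V\setminus\{p\}$, put $u(v)=u(\pi_c(v))$, where $c$ is the neighbor of $p$ on $[p,v]$. Define $u$ on $G$ by $u(h^n)=-n$, and $u(g)=u(gp)$ for $g\notin G_p$. Then $u(hg)=u(g)-1$ for all $g$. We claim that
\begin{equation}\label{eq.u}
\sum_{g\in G_p\backslash G}|u(gs)-u(g)|^2<\infty\quad\text{for all }s\in G .
\end{equation}
Let $v_0,\ldots,v_m$ be the points of $V$ on $[p,sp]$. Discard the finitely many cosets $G_pg$ for which some $gv_i$ equals $p$. It suffices to show, for each $i$, that $u(gv_i)-u(gv_{i-1})$ is square summable over the other cosets. This difference vanishes unless the piece containing $gv_{i-1}$ and $gv_i$ also contains $p$, which only happens in case (b). There, choose the representative $g$ with $u(gv_i)\in[0,1)$. The distances from $gv_i$ to $gv_{i-1}$ on the circle are square summable by \eqref{eq.circle}, and $u$ is Lipschitz on a neighborhood of the arc $u^{-1}([0,1])$. This proves \eqref{eq.u}.

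Join the unit vectors $\sqrt{d\nu_n/d\nu_0}$ by arcs of great circles, traversed at constant speed $\delta_n$ during $[n,n+1]$. This defines equivalent probability measures $\nu_t$, $t\in\R$, and $\sum_n\delta_n^2<\infty$. By the Cauchy--Schwarz inequality,
$$\sum_{n\in\Z}H^2(\nu_{t+n},\nu_{t'+n})\leq|t-t'|^2\sum_{n\in\Z}\delta_n^2 .$$
By \eqref{eq.u}, the measures $\eta_g=\nu_{u(g^{-1})}$ satisfy \eqref{eq.kakutani}. They have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.examples}]
The action in Proposition \ref{prop.partition} is essentially free and preserves the measure $\sum_v\sigma_v\sim\mu$. It is conservative, since each $G_v\actson(U_v,\sigma_v)$ is pmp. These pmp actions are ergodic. So there is one ergodic component for each $G$-orbit in $V$, and each component is of type II$_\infty$.

1. Use the Bass--Serre tree of the free product $\Lambda*\Z$, or two curves on the surface. Then $V$ consists of two orbits.

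2. View $\Lambda*\Z$ as an HNN extension of $\Lambda$ over the trivial group, or use one curve. Then $V$ is a single orbit. The pmp shift action on $Y=\{0,1\}^V$ is ergodic. The function on $X\times Y$ that equals $y_v$ on $U_v\times Y$ is invariant and not constant. So $G\actson X$ is not weakly mixing.

3. Write $\F_n$ as the fundamental group of a graph of groups with one vertex group $\Z$ and $n-1$ loops with trivial groups, or use one curve. Then $V=G/G_p$ and $G_p\cong\Z$. Let $\Z\actson Y$ be an ergodic nonsingular Bernoulli action. It is conservative, because its measure is nonatomic. Let $G\actson\widetilde Y$ be given by Lemma \ref{lem.extend}.

The product $G\actson X\times\widetilde Y$ is a Bernoulli action. It is induced from $G_p\actson U_p\times\widetilde Y$, which is isomorphic to $\Z\actson Y\times Y'$ for a pmp Bernoulli action $\Z\actson Y'$. Induction preserves ergodicity and the associated flow. On the product of a conservative action and a mixing pmp action, every invariant function depends only on the first variable; see \cite[Theorem 2.3]{SW81} and \cite[Remark 7.4]{AIM19}. Applied to the Maharam extension of $Y$, this shows that $Y\times Y'$ is ergodic and has the same associated flow as $Y$.

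Finally, $\Z$ admits ergodic Bernoulli actions of type III$_\lambda$ for every $\lambda\in[0,1]$, by \cite[Theorem A]{BV20}.
\end{proof}

\section{\boldmath Groups without Bernoulli actions of type III$_0$}

Part 3 of Theorem \ref{thm.examples} does not extend to all free products $\Lambda*\Z$.

\begin{proposition}\label{prop.noIII0}
If $G$ has an infinite subgroup $\Lambda$ with $H^1(\Lambda,\ell^2(\Lambda))=\{0\}$, then $G$ has no ergodic nonsingular Bernoulli action of type III$_0$. For such a $\Lambda$, for instance $\operatorname{SL}_3(\Z)$, the types of the nonatomic ergodic Bernoulli actions of $\Lambda*\Z$ are exactly II$_1$, II$_\infty$ and III$_\lambda$ with $\lambda\in(0,1]$.
\end{proposition}

\begin{proof}
The restriction to $\Lambda$ of a Bernoulli action $G\actson X$ is a Bernoulli action with a larger base. By \cite[Theorem 3.1]{VW17}, there is a $\Lambda$-invariant set $U\subset X$ of positive measure on which $\Lambda$ acts ergodically and preserves an equivalent probability measure. If $G\actson X$ is ergodic, restriction to $U\times\R$ embeds $L^\infty(X\times\R)^G$ equivariantly into $L^\infty(U\times\R)^\Lambda\cong L^\infty(\R)$. So the associated flow is transitive, and the type is not III$_0$.

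For $\Lambda*\Z$, the types II$_1$ and III$_\lambda$, $\lambda\in(0,1]$, occur by \cite[Proposition 7.1]{VW17}. Type II$_\infty$ occurs by Theorem \ref{thm.examples}.
\end{proof}

\end{document}
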